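\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Bounded analytic truncations on the tridisc]{Bounded analytic truncations on the tridisc and applications to Taylor coefficients}
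\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Polydisc algebra, de Leeuw--Kahane--Katznelson theorem, Riesz projection, maximal function, Hardy martingale}
\subjclass[2020]{32A35, 42B05, 42B30, 46J15, 60G46}

\begin{document}

\begin{abstract}
We prove that every square summable family indexed by $\N^3$ is dominated by the Taylor coefficients of a function which is holomorphic in the tridisc and continuous up to the boundary. This analytic version of the de Leeuw--Kahane--Katznelson theorem has been known since 1981 in one and two variables. The proof rests on a Kolmogorov type inequality for the triple Riesz projection, obtained by cutting a three-parameter expansion along a level set and telescoping pointwise. We also characterize the sets on which the coefficients can be prescribed in $\ell^2$, and show that analytic polynomials of degree $N$ in three variables can be truncated at the cost of a power of $\log\log N$.
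\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\D$ be the unit disc, $\T$ the unit circle with normalized measure, and $\N=\{0,1,\dots\}$. The Hardy space $H^p(\T^n)$ consists of the functions in $L^p(\T^n)$ with spectrum in $\N^n$. The polydisc algebra $A(\D^n)$ consists of the continuous ones, with the supremum norm. We write $P$ for the Riesz projection, which keeps the frequencies in $\N^n$.

The Taylor coefficients of a function in $A(\D^n)$ are square summable. The following notions express that nothing more can be said about them.

\begin{defn}[Majorization]
We say that $A(\D^n)$ has the majorization property if there is a constant $C$ such that for each $a\in\ell^2(\N^n)$ there exists $F\in A(\D^n)$ with
\[
\|F\|_\infty\le C\|a\|_{\ell^2}\qquad\text{and}\qquad|\widehat F(\xi)|\ge|a_\xi|\quad\text{for all }\xi\in\N^n.
\]
\end{defn}

\begin{defn}[Interpolation sets]
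A set $\Lambda\subset\N^n$ is an interpolation set for $A(\D^n)$ if each element of $\ell^2(\Lambda)$ is the restriction of $\widehat F$ for some $F\in A(\D^n)$. It is a $\Lambda(2)$ set if $\|v\|_2\le C\|v\|_1$ for all polynomials $v$ with spectrum in $\Lambda$.
\end{defn}

This paper is concerned with the following problem.

\medskip
\textit{Question: Does the majorization property hold in more than two variables, and what are the interpolation sets there?}
\medskip

We first review what is known.
\begin{enumerate}[(i)]
\item Without the requirement of analyticity, majorization by continuous functions is the theorem of de Leeuw, Kahane and Katznelson \cite{LKK}. They truncate a random Fourier series and correct the error by iteration. Another proof, of much wider scope, is due to Nazarov \cite{N}.

\smallskip
\item Truncation destroys analyticity. In one variable this can be repaired by duality, since $P$ has weak type $(1,1)$. Lacunary sets are interpolation sets for $A(\D)$; see Vinogradov \cite{Vi} and Fournier \cite{F}. In 1981 Kislyakov \cite{K} proved the majorization property for $A(\D)$ and for $A(\D^2)$.

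\smallskip
\item The general form of analytic truncation is the theorem of Jones \cite{J} that $(H^1(\T),H^\infty(\T))$ is $K$-closed in $(L^1,L^\infty)$; see also \cite{Pi}, where the case of the polydisc is recorded as open. Kislyakov and Xu \cite{KX} extended it to $\T^2$, and an abstract version appears in \cite{KZ}. The method for $\T^2$ uses a weak type estimate in one variable and an outer function in the other. It leaves no room for a third variable, because the double Riesz projection is not of weak type $(1,1)$ and the modulus of an analytic function on $\T^2$ cannot be prescribed freely. We know of no earlier answer to the Question for any $n\ge3$.
\end{enumerate}

Our first goal is to answer the Question in three variables.

\begin{thm}\label{thm-main}
The algebra $A(\D^3)$ has the majorization property. Its interpolation sets are exactly the $\Lambda(2)$ subsets of $\N^3$.
\end{thm}

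Both statements come from one inequality, for which we need two norms.

\begin{defn}
Let $\rho_a=1-2^{-a}$ for $a\in\N$. For $s\in\N^3$ let $D_s$ be the multiplier on $H^2(\T^3)$ with symbol
\[
\mu_s(\xi)=\prod_{i=1}^3 2^{-s_i}(\xi_i+1)\rho_{s_i}^{\,\xi_i}\qquad(0^0=1).
\]
For $v\in H^2(\T^3)$ we set
\[
\|v\|_{B_q}=\Big(\sum_{s\in\N^3}\|D_sv\|_q^2\Big)^{1/2},\qquad
\|v\|_*=\sup\Big\{\Big|\int_{\T^3}v\overline F\Big|:F\in A(\D^3),\ \|F\|_\infty\le1\Big\}.
\]
\end{defn}

The first is a Besov norm of mixed smoothness zero. Since $\sum_s\mu_s(\xi)^2\sim1$, we have $\|v\|_{B_2}\sim\|v\|_2$. By Fej\'er's theorem the second is unchanged if $F$ ranges over the unit ball of $H^\infty(\T^3)$.

\begin{thm}\label{thm-ineq}
For each $\theta\in(0,1)$ there is a constant $C_\theta$ such that
\[
\|v\|_{B_1}\le C_\theta\|v\|_*^{\theta}\|v\|_2^{1-\theta},\qquad v\in H^2(\T^3).
\]
In particular $\|Pg\|_{B_1}\le C_\theta\|g\|_1^\theta\|Pg\|_2^{1-\theta}$ whenever $g\in L^1(\T^3)$ and $Pg\in L^2(\T^3)$.
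\end{thm}

The proof starts from the mechanism that Bui, Duong and Ly \cite{BDL}, after Calder\'on \cite{Ca} and Song and Yan \cite{SY}, use to produce bounded atoms. They cut a reproducing formula along the tents over the level sets of a maximal function. The pieces keep their cancellation. At each point the sum over scales collapses to the values at the ends of the retained range, and the maximal function controls these. The result is an $L^\infty$ bound in which no singular integral has to be estimated. We use this mechanism with analyticity in the role of cancellation.

The obstacle is that with three scale parameters the retained range is a staircase, and the collapsed sum has a term for each corner. Many corners can occur only if an average which is small at some scale becomes large upon refinement in each of two different variables. Each of these two events is rare and involves fine scales in one variable only. A product of two one-variable analytic cut-offs therefore detects their coincidence. This product is analytic in both variables, so it may be used to stop the summation in the remaining one. When only one variable remains, stopping replaces a box of scales by a smaller box and creates no new corners. This is the new step, and it is where $n=3$ is used.

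We carry this out for Hardy martingales \cite{G}, and return to the torus by a conditional expectation as in Varopoulos \cite{Va}. The iteration of Rubio de Francia \cite{R} supplies the maximal function.

\medskip
Our second goal is to truncate general polynomials. Cutting a polynomial of degree $N$ at a fixed height and projecting back costs a factor $(\log N)^3$ in the supremum norm. The same construction reduces this loss exponentially.

\begin{thm}\label{thm-poly}
Let $N\ge3$ and $0<\eps\le1$. Let $f$ be an analytic polynomial on $\T^3$ of degree at most $N$ in each variable with $\|f\|_4\le1$. Then there exists $F\in H^\infty(\T^3)$ with
\[
\|F-f\|_2\le\eps\qquad\text{and}\qquad\|F\|_\infty\le C\eps^{-3}\big(\log\log(N/\eps)\big)^{45},
\]
where $C$ is an absolute constant.
\end{thm}

We have not tried to optimize exponents. We do not know whether the dependence on $N$ can be removed, so we do not obtain the full theorem of Jones on $\T^3$. The Question is also left open for $n\ge4$.

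Section \ref{sec-prelim} contains the cut-off functions and the maximal estimates. Theorems \ref{thm-ineq} and \ref{thm-poly} are proved in Section \ref{sec-main}, and the two parts of Theorem \ref{thm-main} are deduced in Section \ref{sec-app}.

\bigskip
\textbf{Notation.} The letter $C$ stands for an absolute constant whose value may change; any dependence on a parameter is shown by a subscript. Triples are ordered coordinatewise, and $[0,t]=\{s:0\le s\le t\}$. A \emph{box} is a product of three intervals of integers, called its sides. Inequalities between functions hold almost everywhere.

\section{Some cut-off and maximal function estimates}\label{sec-prelim}

Fix an integer $M\ge2$ and put $I=\{0,\dots,M\}$. We work on the torus $\Omega=(\T^{M+2})^3$ with expectation $\E$. Its coordinates form three blocks $(\zeta^i_0,\dots,\zeta^i_{M+1})$, $i=1,2,3$.

For $0\le a\le M+1$ let $\FF^i_a$ be generated by the $\zeta^i_k$ with $k<a$ together with all variables of the other two blocks. Let $\FF^i_\infty$ be the full $\sigma$-algebra. The corresponding conditional expectations $\E^i_a$ commute. For a triple $s$ we put
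\[
\FF_s=\FF^1_{s_1}\cap\FF^2_{s_2}\cap\FF^3_{s_3},\qquad\E_s=\E^1_{s_1}\E^2_{s_2}\E^3_{s_3}.
\]
We write $s^j$ for the triple obtained from $s$ by replacing $s_j$ by $\infty$. Three applications of Doob's inequality give
\begin{equation}\label{eq-doob}
\big\|\max_s|\E_sg|\big\|_p\le8\|g\|_p,\qquad p\ge2.
\end{equation}

Let $\AAA_i$ be the space of bounded functions on $\Omega$ whose spectrum contains only frequencies for which the $i$th block is zero or has a positive last nonzero entry. Let
\[
\AAA^0=\{F\in\AAA_1\cap\AAA_2\cap\AAA_3:\ \E^i_0F=0\text{ for }i=1,2,3\}.
\]
The first lemma collects standard facts about Hardy martingales.

\begin{lem}\label{lem-alg}
\begin{enumerate}[{\rm(a)}]
\item The space $\AAA_i$ is an algebra. It is closed under bounded convergence in measure and under all $\E^j_a$, and $\E^i_a$ is multiplicative on it.
\item If $F\in\AAA_i$, $\E^i_aF=0$, and $G$ is bounded and $\FF^i_a$-measurable, then $FG\in\AAA_i$ and $\E^i_a(FG)=0$.
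\item Let $0\le g\in L^2$, $\E^i_ag=1$ and $T\ge1$. There exists $\psi\in\AAA_i$, depending only on the variables on which $g$ depends, such that
\[
|\psi|\le1,\quad|\arg\psi|\le\tfrac\pi8,\quad\E^i_a\psi=(1+T)^{-1/4},\quad|\psi|\ge2^{-1/4}\text{ on }\{g\ge T\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The frequencies allowed in $\AAA_i$ form a semigroup, and the last nonzero entry of a sum of two of them occurs at the later of the two positions. The operator $\E^i_a$ keeps the frequencies whose $i$th block vanishes from position $a$ onwards. This gives (a) and (b).

For (c), let $h$ be $1$ plus twice the part of the Fourier series of $g$ on which the $i$th block has a positive last nonzero entry. Then $\re h=g$ and $\E^i_ah=1$. The function $\Psi(w)=(w/(w+T))^{1/4}$ is continuous on $\{\re w\ge0\}$ and holomorphic inside. It satisfies $|\Psi|\le1$, $|\arg\Psi|\le\pi/8$, and $|\Psi(w)|\ge2^{-1/4}$ for $|w|\ge T$. Put $\psi=\Psi(h)$.

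The Fej\'er means $h_n$ of $h$ lie in $\AAA_i$ and satisfy $\re h_n\ge0$ and $\E^i_ah_n=1$. Approximating $\Psi$ by polynomials on half-discs, we see from (a) that $\Psi(h_n)\in\AAA_i$ and $\E^i_a\Psi(h_n)=\Psi(1)$. It remains to let $n\to\infty$.
\end{proof}

The next lemma detects growth in two directions at once.

\begin{lem}\label{lem-pair}
Let $1\le U\in L^2$, $s\in I^3$, $T\ge1$ and $\{i,j,k\}=\{1,2,3\}$. There is an $\FF^i_{s_i}$-measurable function $\sigma$ such that $e^{-\sigma}\in\AAA_j\cap\AAA_k$ and
\[
|\im\sigma|\le\re\sigma,\qquad\E\re\sigma\le40\,T^{-1/4},\qquad
\min(\E_{s^j}U,\E_{s^k}U)\le Te^{\re\sigma}\,\E_sU.
\]
\end{lem}

\begin{proof}
Put $g=\E_{s^j}U/\E_sU$ and $g'=\E_{s^k}U/\E_sU$, so that $\E^j_{s_j}g=\E^k_{s_k}g'=1$. Let $\psi\in\AAA_j$ and $\psi'\in\AAA_k$ be given by Lemma \ref{lem-alg}(c), and write $\eta=(1+T)^{-1/4}$. Define
\[
\sigma_T=(\psi-\eta)(\psi'-\eta)+4\eta=\psi\psi'+\eta(4+\eta-\psi-\psi').
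\]
The function $\psi'$ is $\FF^j_{s_j}$-measurable, $\psi$ is $\FF^k_{s_k}$-measurable, and both are $\FF^i_{s_i}$-measurable. By Lemma \ref{lem-alg}(b), the first expression shows that $\sigma_T\in\AAA_j\cap\AAA_k$ and $\E\sigma_T=4\eta$. Both terms of the second expression lie in the sector $\{|\im w|\le\re w\}$. Moreover $\re\sigma_T\ge\re(\psi\psi')\ge1/2$ where $\min(g,g')\ge T$.

Now put $\sigma=2\sum_{l\ge0}\sigma_{e^lT}$. Then
\[
\E\re\sigma\le8T^{-1/4}(1-e^{-1/4})^{-1}\le40\,T^{-1/4},
\]
so the series converges absolutely almost everywhere. Counting the $l$ with $e^lT\le\min(g,g')$ gives $\min(g,g')\le Te^{\re\sigma}$. Finally $e^{-\sigma}\in\AAA_j\cap\AAA_k$ by Lemma \ref{lem-alg}(a).
\end{proof}

We shall need a maximal function which is the distribution function of a positive adapted measure on the set of scales. On a finite grid this costs only a logarithm.

\begin{lem}\label{lem-maj}
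Let $p\ge2$, $m\ge3$, and let $G=G^1\times G^2\times G^3\subset I^3$ with $|G^i|\le m$. For $s\in G$ let $0\le V_s\in L^p$ be $\FF_s$-measurable. There exist $\FF_s$-measurable functions $\nu_s\ge0$, $s\in G$, such that
\[
\sum_{t\in G,\ t\le s}\nu_t\ge V_s\quad(s\in G),\qquad
\Big\|\sum_{s\in G}\nu_s\Big\|_p\le C(p\log m)^2\big\|\max_{s\in G}V_s\big\|_p.
\]
\end{lem}

\begin{proof}
Let $\MM_ig=\max_{a\in G^i}\E^i_ag$. We first recall that for $g_1,\dots,g_n\ge0$ and $n\ge3$,
\begin{equation}\label{eq-l1}
\Big\|\sum_l\MM_ig_l\Big\|_p\le Cp\log n\,\Big\|\sum_lg_l\Big\|_p.
\end{equation}
Indeed, let $q=1+(2\log n)^{-1}$. The weighted Doob inequality states that
\[
\E[(\MM_ig)^qw]\le(2q')^q\,\E[g^q\MM_iw],\qquad g,w\ge0;
\]
see \cite[Section 3.2]{HNVW}. We sum over $l$ and take the supremum over $w$ in the unit ball of $L^{(p/q)'}$, where $\MM_i$ has norm at most $p$. This gives $\|(\sum_l(\MM_ig_l)^q)^{1/q}\|_p\le2q'p\|\sum_lg_l\|_p$. Since $n^{1/q'}\le2$, H\"older's inequality yields \eqref{eq-l1}.

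Put $A_a=\max\{V_t:t\in G,\ t_1\le a\}$. With all indices ranging over the grid, define nonnegative functions $\alpha_a$, $\beta_{ab}$ and $\nu_{abc}$ by
\[
\sum_{a'\le a}\alpha_{a'}=A_a,\qquad
\sum_{b'\le b}\beta_{ab'}=\max_{b'\le b}\E^2_{b'}\alpha_a,\qquad
\sum_{c'\le c}\nu_{abc'}=\max_{c'\le c}\E^3_{c'}\beta_{ab}.
\]
For $s=(a,b,c)$ the function $\nu_s$ is $\FF_s$-measurable, and
$\sum_{t\le s}\nu_t\ge\E^3_c\E^2_bA_a\ge V_s$.
Furthermore $\sum\nu_s=\sum\MM_3\beta_{ab}$, $\sum\beta_{ab}=\sum\MM_2\alpha_a$ and $\sum\alpha_a=\max V_s$. Two applications of \eqref{eq-l1} finish the proof.
\end{proof}

Finally we describe the passage between $\Omega$ and $\T^3$. Let $\varphi(w,\zeta)=(w+\zeta)/(1+\overline w\zeta)$. Starting from $X^i_0=0$, define a random walk in $\D$ by one of the following two rules, for $0\le a\le M$:
\begin{enumerate}
\item[(W1)] $X^i_{a+1}=\rho_{a+1}\,\varphi(X^i_a/\rho_{a+1},\zeta^i_a)$, so that $|X^i_a|=\rho_a$;
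\item[(W2)] $X^i_{a+1}=\varphi(X^i_a,\zeta^i_a/2)$.
\end{enumerate}
The second is a variant of the walks used by Edgar \cite{E}. In both cases put $X^i=\varphi(X^i_{M+1},\zeta^i_{M+1})\in\T$. We write $X=(X^1,X^2,X^3)$ and $X_t=(X^1_{t_1},X^2_{t_2},X^3_{t_3})$.

\begin{lem}\label{lem-walk}
For either rule the following hold.
\begin{enumerate}[{\rm(a)}]
\item The law of $X_t$ is invariant under rotation of each coordinate, $X$ is uniformly distributed on $\T^3$, and $X^i\in\AAA_1\cap\AAA_2\cap\AAA_3$. For $v\in L^1(\T^3)$ and finite $t$, the function $\E_tv(X)$ is the Poisson integral of $v$ evaluated at $X_t$.
\item If $F\in\AAA^0$, then $\E[F\,|\,X]=X^1X^2X^3F^\flat(X)$ for some $F^\flat\in H^\infty(\T^3)$ with $\|F^\flat\|_\infty\le\|F\|_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplying all variables of one block by a unimodular number rotates the corresponding walk. Each step is holomorphic in the new variable and equals the previous position when that variable is $0$. So the remaining claims in (a) follow from the mean value property, first for continuous $v$ and then by density.

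If $\xi\in\mathbb Z^3$ and $\xi_i\le0$, then $\overline{X^\xi}\in\AAA_i$. Hence $\E^i_0(F\overline{X^\xi})=0$ by Lemma \ref{lem-alg}(a). This proves (b).
\end{proof}

\section{Bounded analytic truncations in three variables}\label{sec-main}

In this section we prove a truncation result on $\Omega$, and then deduce Theorems \ref{thm-ineq} and \ref{thm-poly} from it.

\subsection{Truncation of Hardy martingales}

Suppose we are given functions $d_s$, $s\in I^3$, with
\begin{equation}\label{eq-ds}
d_s\in\AAA_i\quad\text{and}\quad\E^i_{s_i}d_s=0\qquad(i=1,2,3).
\end{equation}
For a box $B\subset I^3$ write $f_B=\sum_{s\in B}d_s$, and let $f=f_{I^3}$.

Suppose also that we are given grids $G_r=G_r^1\times G_r^2\times G_r^3$ with
\[
(0,0,0)\in G_0\subset G_1\subset\dots\subset G_R=I^3,\qquad|G^i_r|\le m_r,\qquad3\le m_0\le\dots\le m_R.
\]
Every box is called \emph{$0$-thin}. For $r\ge1$ a box is \emph{$r$-thin} if, for some $i$, its $i$th side does not meet $G^i_{r-1}$.

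\begin{prop}\label{prop-trunc}
Let $p\ge600$ and $0<\eps\le1$. Let $0\le W_r\in L^p$, $0\le r\le R$, satisfy
\begin{equation}\label{eq-W}
|f_B|\le\E_tW_r\quad\text{whenever $B$ is $r$-thin and }B\subset[0,t],
\end{equation}
for $t\in I^3$ and for $t=(\infty,\infty,\infty)$. Put $\ell_r=p(r+1)\log m_r$ and
\[
\NN=\sum_{r=0}^R\ell_r^{21}\,m_r^{216/p}\,\|W_r\|_p.
\]
Then there exists $F\in\AAA^0$ with $\|F\|_\infty\le C\eps^{-600/p}\NN$ and $\|F-f\|_2\le C\eps\NN$.
\end{prop}

\begin{proof}
Put $\delta=\eps^8$, $Q=p/2$ and
\[
b_r=\ell_r^{21}(m_r^3/\delta)^{72/p},\qquad T_r=\big(m_r^3(r+1)^2/\delta\big)^4,\qquad L_r=C_0\ell_r^2,
\]
where $C_0\ge1$ is an absolute constant to be fixed shortly. By homogeneity we may assume that $\NN=\delta^{72/p}$, that is, $\sum_rb_r\|W_r\|_p=1$.

\medskip
\noindent\textbf{Step 1: the maximal function.}
Let $Y^{(0)}=1+\sum_rb_rW_r$. Given $Y^{(n)}$, put $V^{(n)}_s=(\E_s(Y^{(n)})^Q)^{1/Q}$. By \eqref{eq-doob} in $L^2$ we have $\|\max_sV^{(n)}_s\|_p\le2\|Y^{(n)}\|_p$.

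For each $r$ apply Lemma \ref{lem-maj} to $V^{(n)}_s/L_r$ on $G_r$, and extend the resulting family by zero to $I^3$. Let $(\nu^{(n)}_s)$ be the sum of these families over $r$, and let $Y^{(n+1)}=\sum_s\nu^{(n)}_s$. Then
\[
\|Y^{(n+1)}\|_p\le\frac{C}{C_0}\sum_r(r+1)^{-2}\,\|Y^{(n)}\|_p\le\frac12\|Y^{(n)}\|_p,
\]
provided $C_0$ is large enough. Define
\[
Y=\sum_nY^{(n)},\qquad\nu_s=\sum_n\nu^{(n)}_s,\qquad Z_s=\sum_{t\in I^3,\ t\le s}\nu_t,
\]
where in $Z_s$ the entries of $s$ may be infinite. The function $Z_s$ is $\FF_s$-measurable and nondecreasing in $s$. We have
\begin{equation}\label{eq-Y}
\|Y\|_p\le4,\qquad Y\ge1,\qquad Y\ge b_rW_r,\qquad Y\ge Z_s,
\end{equation}
and the conditional Minkowski inequality gives
\begin{equation}\label{eq-YZ}
(\E_sY^Q)^{1/Q}\le\sum_nV^{(n)}_s\le L_rZ_s,\qquad s\in G_r.
\end{equation}

\medskip
\noindent\textbf{Step 2: the truncation.}
For $s\in G_r$ and $i=1,2,3$ let $\sigma^i_{r,s}$ be given by Lemma \ref{lem-pair} with $U=Y^Q$ and $T=T_r$. For $a\in I$ set
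\[
\Sigma^i_a=\sum_{r=0}^R\ \sum_{s\in G_r,\ s_i\le a}\sigma^i_{r,s},\qquad y^i_a=\re\Sigma^i_a,\qquad\phi^i_a=\exp(-\Sigma^i_a).
\]
Then $\phi^i_a$ is $\FF^i_a$-measurable and belongs to $\AAA_j$ for both $j\ne i$. Also
\begin{equation}\label{eq-y}
\E y^i_M\le40\sum_rm_r^3T_r^{-1/4}\le80\,\delta.
\end{equation}
Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Put $\lambda=8\delta^{-1/p}$ and $\chi_s=\chi(Z_s/\lambda)$, and define
\[
F=\sum_{s\in I^3}\chi_s\,\phi^1_{s_1}\phi^2_{s_2}\phi^3_{s_3}\,d_s.
\]
By \eqref{eq-ds} and Lemma \ref{lem-alg}(b), the function $\chi_s\phi^1_{s_1}d_s$ lies in $\AAA_1$ and is annihilated by $\E^1_0$. By Lemma \ref{lem-alg}(a) this remains true after multiplication by $\phi^2_{s_2}\phi^3_{s_3}\in\AAA_1$. The other two blocks are treated in the same way. Hence $F\in\AAA^0$.

Put $\phi^i_{M+1}=0$ and $\pi^i_a=\phi^i_a-\phi^i_{a+1}$. Since $\phi^i_a=\sum_{a'\ge a}\pi^i_{a'}$,
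\begin{equation}\label{eq-F}
F=\sum_{\tau\in I^3}\pi^1_{\tau_1}\pi^2_{\tau_2}\pi^3_{\tau_3}S_\tau,\qquad\text{where}\quad S_\tau=\sum_{s\le\tau}\chi_sd_s.
\end{equation}
If $|\im w|\le\re w$, then $|1-e^{-w}|\le2\min(1,\re w)\le C(1-e^{-\re w/2})$. We apply this to $w=\Sigma^i_{a+1}-\Sigma^i_a$ and to $w=\Sigma^i_M$. Summing over $a$ we obtain
\begin{equation}\label{eq-pi}
\sum_{a\in I}|\pi^i_a|\,e^{y^i_a/2}\le C,\qquad\sum_{a<M}|\pi^i_a|+|\pi^i_M-1|\le C\min(1,y^i_M).
\end{equation}

\medskip
\noindent\textbf{Step 3: the shape of the level set.}
Fix $\tau\in I^3$ and a point of $\Omega$ at which all the inequalities above hold. Put
\[
\Gamma=\exp(y^1_{\tau_1}+y^2_{\tau_2}+y^3_{\tau_3}),\qquad K_r=L_r(T_r\Gamma)^{1/Q}.
\]
The numbers $K_r$ increase with $r$, and $K_r\ge L_r\ge1$. By \eqref{eq-Y} we have $Z_{s^j}^Q\le\E_{s^j}Y^Q$. So Lemma \ref{lem-pair} and \eqref{eq-YZ} give
\begin{equation}\label{eq-key}
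\min(Z_{s^j},Z_{s^k})\le K_rZ_s\qquad\text{for }s\in G_r,\ s\le\tau,\ j\ne k.
\end{equation}

Fix $r$, and let $\tau'$ be the largest element of $G_r$ with $\tau'\le\tau$. For $a\in G^i_r$ with $a\le\tau'_i$, let $z_i(a)$ be the value of $Z$ at the point obtained from $\tau'$ by replacing $\tau'_i$ by $a$. Let $a_i$ be the largest such $a$ with $z_i(a)\le K_r^2\lambda$, and put $a_i=-1$ if there is none. Let $a_i'$ be the smallest element of $G^i_r\cup\{M+1\}$ exceeding $a_i$. Define
\begin{align*}
\TT_r&=\{s\in[0,\tau']:\ s_i\le a_i\text{ for some }i\},\\
\UU_r&=\{s\in[0,\tau]:\ s_i>\tau'_i\text{ or }a_i<s_i<a'_i\text{ for some }i\}.
\end{align*}
Thus $\TT_r$ is a union of at most three boxes $[0,t]$ with $t\in G_r$ and $Z_t\le K_r^2\lambda$. The set $\UU_r$ is a union of at most six boxes, each having a side which misses the corresponding $G^i_r$. In particular $\UU_R=\emptyset$. We claim that
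\begin{equation}\label{eq-cover}
\{s\in[0,\tau]:\chi_s\ne0\}\subset\TT_r\cup\UU_r.
\end{equation}

Indeed, if $s\le\tau$ lies in neither set, then $a'=(a_1',a_2',a_3')\le s\le\tau'$. Hence $a'\in G_r$, and $z_i(a_i')>K_r^2\lambda$ for each $i$ by the choice of $a_i$. We use \eqref{eq-key} at $(a_1',a_2',\tau'_3)$ with $\{j,k\}=\{1,2\}$, and at $(a_1',\tau_2',a_3')$ with $\{j,k\}=\{1,3\}$. This gives
\[
Z_{(a_1',a_2',\tau_3')}>K_r\lambda\qquad\text{and}\qquad Z_{(a_1',\tau_2',a_3')}>K_r\lambda.
\]
A third use of \eqref{eq-key}, at $a'$ with $\{j,k\}=\{2,3\}$, gives $Z_s\ge Z_{a'}>\lambda$. So $\chi_s=0$, which proves \eqref{eq-cover}.

\medskip
\noindent\textbf{Step 4: the uniform bound.}
Put $\kappa_0=\one_{\TT_0}$ and
\[
\kappa_r=(\one_{\TT_r}-\one_{\TT_{r-1}})\,\one_{\UU_{r-1}\cup\,\UU_r},\qquad1\le r\le R.
\]
If $s\le\tau$ and $\chi_s\ne0$, then \eqref{eq-cover} shows that the last factor may be omitted at $s$, and that $s\in\TT_R$. Therefore
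\[
S_\tau=\sum_{r=0}^R\sum_s\kappa_r(s)\chi_sd_s.
\]

Fix $r$ and cut each axis at the ends of the sides of the boxes which make up the sets in the definition of $\kappa_r$. This splits $I^3$ into a bounded number of boxes, on each of which $\kappa_r$ is constant and equal to $0$ or $\pm1$. Let $B$ be one on which $\kappa_r\ne0$. Since the grids are nested, $B$ is $r$-thin, and $B\subset[0,t]$ for some $t\in G_r$ with $Z_t\le K_r^2\lambda$. By \eqref{eq-W}, \eqref{eq-Y} and \eqref{eq-YZ}, every box $B'\subset B$ satisfies
\[
|f_{B'}|\le b_r^{-1}\E_tY\le b_r^{-1}L_rZ_t\le b_r^{-1}K_r^3\lambda.
\]
The sum over $B$ now collapses, by the following lemma, whose proof we postpone.

\begin{lem}\label{lem-abel}
For every $t\in I^3$ and every box $B\subset[0,t]$,
\[
\Big|\sum_{s\in B}\chi_sd_s\Big|\le C(1+Z_t/\lambda)^3\max_{B'\subset B}|f_{B'}|,
\]
where the maximum is over boxes.
\end{lem}

It follows that $|S_\tau|\le C\lambda\sum_rK_r^9/b_r$. Since $p\ge600$,
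\[
K_r^9=C_0^9\,\ell_r^{18}\big(m_r^3(r+1)^2/\delta\big)^{72/p}\,\Gamma^{18/p}\le C(r+1)^{-2}\,b_r\,\Gamma^{1/2}.
\]
Thus $|S_\tau|\le C\lambda\Gamma^{1/2}$. Inserting this in \eqref{eq-F} and using the first estimate in \eqref{eq-pi}, we get
\[
\|F\|_\infty\le C\lambda\le C\delta^{-73/p}\NN\le C\eps^{-600/p}\NN.
\]

\medskip
\noindent\textbf{Step 5: the error.}
For every box $B$ we have $|f_B|\le W_0\le Y$. On the set $\{Y\le\lambda/2\}$ all $\chi_s$ equal $1$, so that $S_\tau=f_{[0,\tau]}$. There \eqref{eq-F} and \eqref{eq-pi} give
\[
|F-f|\le C\,Y\sum_{i=1}^3\min(1,y^i_M).
\]
On the set $\{Y>\lambda/2\}$ we have $|F-f|\le CY$, and this set has measure at most $(8/\lambda)^p=\delta$. By H\"older's inequality, \eqref{eq-Y} and \eqref{eq-y},
\[
\|F-f\|_2\le C\delta^{1/4}\|Y\|_4\le C\delta^{1/4-72/p}\NN\le C\eps\NN.
\]
This proves the proposition.
\end{proof}

It remains to prove Lemma \ref{lem-abel}.

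\begin{proof}[Proof of Lemma \ref{lem-abel}]
Let $h$ be the function on $\Pi=\prod_i[-1,t_i]\subset\mathbb R^3$ which equals $\nu_u/\lambda$ on the cube $u+(-1,0]^3$. Let $z(x)$ be the integral of $h$ over $\prod_i[-1,x_i]$. Then $z$ is continuous, is a polynomial on each cube, vanishes on the faces $x_i=-1$, and satisfies $z(s)=Z_s/\lambda$.

Let $c_u$ be the integral of $\partial_1\partial_2\partial_3(\chi\circ z)$ over $u+(-1,0]^3$. Then $\chi_s=1+\sum_{u\le s}c_u$, and so
\[
\sum_{s\in B}\chi_sd_s=f_B+\sum_{u\le t}c_u\,f_{B\cap\{s\ge u\}}.
\]
By the chain rule,
\[
|\partial_1\partial_2\partial_3(\chi\circ z)|\le C\Big(\partial_1z\,\partial_2z\,\partial_3z+\sum_{\{i,j,k\}=\{1,2,3\}}\partial_iz\,\partial_j\partial_kz+\partial_1\partial_2\partial_3z\Big).
\]
Each derivative on the right is nonnegative, and is nondecreasing in the variables in which it is not differentiated. Replace those variables by their largest values $t_i$. The factors in each product then depend on disjoint sets of variables, and each factor integrates to $z(t)$. Hence $\sum_u|c_u|\le C(z(t)^3+z(t)^2+z(t))$, and the lemma follows.
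\end{proof}

\subsection{Proof of Theorem \ref{thm-ineq}}

Since $\|v\|_{B_1}\le C\|v\|_2$, we may assume that $\theta\ge1/2$ and $0<\|v\|_*\le\|v\|_2$. Choose $p\ge600$ with $\theta=(1+600/p)^{-1}$. Fix $M$ and put
\[
\gamma_s=\|D_sv\|_1,\qquad\gamma=\Big(\sum_{s\in I^3}\gamma_s^2\Big)^{1/2}.
\]
It suffices to estimate $\gamma>0$ independently of $M$.

We use the walk (W1). Let $u=z_1z_2z_3v$, $u'=\partial_1\partial_2\partial_3u$ and $\zeta_s=\zeta^1_{s_1}\zeta^2_{s_2}\zeta^3_{s_3}$. The derivative of $X^i_{a+1}$ with respect to $\zeta^i_a$ at the origin is
\[
k_a=(\rho_{a+1}^2-\rho_a^2)/\rho_{a+1}\ge2^{-a-1}.
\]
By Lemma \ref{lem-walk}(a) and the definition of $D_s$,
\[
\E_s\big[u(X)\overline{\zeta_s}\big]=k_{s_1}k_{s_2}k_{s_3}\,u'(X_s),\qquad\E|u'(X_s)|=2^{s_1+s_2+s_3}\gamma_s.
\]
Define $d_s=\gamma_s\operatorname{sgn}(u'(X_s))\,\zeta_s$, where $\operatorname{sgn}w=w/|w|$ and $\operatorname{sgn}0=0$. These functions satisfy \eqref{eq-ds}, and their sum $f$ satisfies
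\begin{equation}\label{eq-corr}
\E\big[u(X)\overline f\big]\ge\gamma^2/8.
\end{equation}

We choose the grids by quantiles. Let $e^i(a)=\gamma^{-2}\sum_{s\in I^3,\ s_i\le a}\gamma_s^2$, and fix $R$ with $2^R\ge M$. For $r<R$ let $G^i_r$ consist of $0$ and of those $a\in I$ for which $(e^i(a-1),e^i(a)]$ contains a multiple of $2^{-r}$. Let $G_R=I^3$ and $m_r=2^r+2$.

Every $r$-thin box is contained in one of at most $3m_r$ boxes $H$ with
\[
\sum_{s\in H}\gamma_s^2\le2^{1-r}\gamma^2.
\]
Namely, $H=I^3$ if $r=0$. If $r\ge1$, one side of $H$ is a maximal interval in $I\setminus G^i_{r-1}$ and the other two are $I$.

For martingale differences $g_a$ and $p\ge2$, Burkholder's square function inequality implies $\|\sum g_a\|_p\le C_p(\sum\|g_a\|_p^2)^{1/2}$. Applying this in each block in turn, we obtain $\|f_H\|_p\le C_p2^{-r/2}\gamma$.

Now $\E_td_s$ equals $d_s$ if $s_i<t_i$ for all $i$, and vanishes otherwise. So for a box $B\subset H$ the function $f_B$ is a signed sum of eight terms $\E_tf_H$. Let $w_r$ be the maximum of $|f_B|$ over all $r$-thin boxes (zero if there are none). By \eqref{eq-doob},
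\[
\|w_r\|_p\le C_p\,m_r^{1/p}\,2^{-r/2}\gamma.
\]

Put $W_r=8\max_{s\in I^3}\E_sw_r$. To check \eqref{eq-W}, let $B$ be $r$-thin with largest element $s$. Then $f_B$ is a polynomial of degree at most one in each of $\zeta^1_{s_1},\zeta^2_{s_2},\zeta^3_{s_3}$. Its eight coefficients are $\FF_s$-measurable and bounded by $\E_s|f_B|$. Hence $|f_B|\le8\E_sw_r\le\E_tW_r$ for all $t\ge s$.

By \eqref{eq-doob} again, and since $217/p<1/2$,
\[
\NN\le C_p\,\gamma\sum_{r\ge0}(r+1)^{42}\,2^{217r/p-r/2}\le C_p\,\gamma.
\]
Let $F$ be given by Proposition \ref{prop-trunc}. By Lemma \ref{lem-walk}(b) we have $\E[u(X)\overline F]=\int v\overline{F^\flat}$. So \eqref{eq-corr} gives
\[
\gamma^2/8\le\|v\|_*\|F\|_\infty+\|v\|_2\|F-f\|_2\le C_p\,\gamma\big(\eps^{-600/p}\|v\|_*+\eps\|v\|_2\big).
\]
The choice $\eps=(\|v\|_*/\|v\|_2)^\theta$ proves the inequality. The last assertion of the theorem follows from $\|Pg\|_*\le\|g\|_1$. \qed

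\subsection{Proof of Theorem \ref{thm-poly}}

It suffices to find $F$ with an error $C\eps$ in place of $\eps$. We use the walk (W2), with $M$ to be chosen, and put $p=600\log(M+1)$.

Let $f_1$ be the orthogonal projection of $f\one_{\{|f|\le1/\eps\}}$ onto the frequencies in $\{0,\dots,N\}^3$. Then $\|f-f_1\|_2\le\eps$ and $\|f_1\|_2\le1$. The Riesz projection on $L^p(\T)$ has norm at most $Cp$, so $\|f_1\|_p\le Cp^3/\eps$. Put $u=z_1z_2z_3f_1$ and
\[
d_s=\prod_{i=1}^3\big(\E^i_{s_i+1}-\E^i_{s_i}\big)\,u(X).
\]
These functions satisfy \eqref{eq-ds}. Since $u$ vanishes on the coordinate planes, their sum is $u(X_{\mathbf M})$, where $\mathbf M=(M+1,M+1,M+1)$.

We have
\[
1-|X^i_{a+1}|^2=(1-|X^i_a|^2)\,\frac{3/4}{|1+\overline{X^i_a}\zeta^i_a/2|^2}.
\]
By subharmonicity, the square root of the last factor has conditional expectation at most $c=\sqrt{3/4}\int_\T|1+\zeta/2|^{-1}$. The Cauchy--Schwarz inequality, which is strict here, gives $c<1$. Hence $\E(1-|X^i_{M+1}|^2)\le c^M$, and
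\[
\|u(X)-u(X_{\mathbf M})\|_2^2=\sum_\xi|\widehat u(\xi)|^2\Big(1-\prod_i\E|X^i_{M+1}|^{2\xi_i}\Big)\le3(N+1)c^M.
\]
We choose $2\le M\le C\log(N/\eps)$ so that this is at most $\eps^2$. Then $p\le C\log\log(N/\eps)$.

Take $R=0$, $G_0=I^3$ and $m_0=M+1$. If a box $B$ has largest element $s$, then $\sum_{s'\in B}d_{s'}$ is a signed sum of eight values $u(X_t)$ with $t_i\le s_i+1$. Put $t_i'=\min(t_i,s_i)$. Harnack's inequality for the Poisson integral of $|u|$, applied in each variable, gives $|u(X_t)|\le27\,\E_{t'}|u(X)|$. The right side is $\FF_s$-measurable. So \eqref{eq-W} holds with $W_0=216\max_t\E_t|u(X)|$, and
\[
\NN\le Cp^{42}\|u\|_p\le Cp^{45}/\eps.
\]

We apply Proposition \ref{prop-trunc} with $\eps^2p^{-45}$ in place of $\eps$. Since $p^{1/p}$ is bounded, we get $F\in\AAA^0$ with $\|F\|_\infty\le C\eps^{-3}p^{45}$ and $\|F-u(X)\|_2\le C\eps$. By Lemma \ref{lem-walk}(b), the function $F^\flat$ satisfies $\|F^\flat-f_1\|_2\le C\eps$ and has the required bound. \qed

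\section{Applications}\label{sec-app}

We now use Theorem \ref{thm-ineq} to prove the two statements of Theorem \ref{thm-main}.

\subsection{Majorization of Taylor coefficients}

We first truncate random series.

\begin{lem}\label{lem-random}
Let $b\in\ell^2(\N^3)$ and $0<\eps\le1$. There exist signs $\omega_\xi=\pm1$ and $G\in A(\D^3)$ such that
\[
\|G\|_\infty\le C\eps^{-3}\|b\|_{\ell^2},\qquad\Big\|G-\sum_\xi\omega_\xi b_\xi z^\xi\Big\|_2\le\eps\|b\|_{\ell^2}.
\]
\end{lem}

\begin{proof}
Assume that $\|b\|_{\ell^2}=1$. Let $\mu(\xi)=\sum_s\mu_s(\xi)^2\sim1$, and put
\[
f=\sum_\xi\omega_\xi b_\xi z^\xi,\qquad\widetilde f=\sum_\xi\omega_\xi b_\xi\,\mu(\xi)^{-1}z^\xi.
\]
By Khintchine's inequality, the average of $\|D_s\widetilde f\|_4^2$ over all signs is at most $C\sum_\xi|b_\xi|^2\mu_s(\xi)^2$. So we can fix signs with $\|\widetilde f\|_{B_4}\le C$.

Let $v\in H^2(\T^3)$. By H\"older's inequality and Theorem \ref{thm-ineq} with $\theta=1/2$,
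\[
\|v\|_{B_{4/3}}\le\|v\|_{B_1}^{1/2}\|v\|_{B_2}^{1/2}\le C\|v\|_*^{1/4}\|v\|_2^{3/4}.
\]
Together with Young's inequality this gives
\[
\Big|\int v\overline f\Big|=\Big|\sum_s\int D_sv\,\overline{D_s\widetilde f}\Big|\le\|v\|_{B_{4/3}}\|\widetilde f\|_{B_4}\le C\eps^{-3}\|v\|_*+\frac\eps2\|v\|_2.
\]
The right side is the support function of the convex set
\[
\{G+h:\ G\in A(\D^3),\ \|G\|_\infty\le C\eps^{-3},\ h\in H^2(\T^3),\ \|h\|_2\le\eps/2\}.
\]
By the Hahn--Banach theorem, $f$ lies in the closure of this set in $H^2(\T^3)$.
\end{proof}

The rest is the iteration of \cite{LKK}.

\begin{proof}[Proof of the first statement of Theorem \ref{thm-main}]
We may assume that $a_\xi\ge0$ and $\|a\|_{\ell^2}=1$. Put $F_0=0$. Given $F_k\in A(\D^3)$, let
\[
E_k=\{\xi:|\widehat F_k(\xi)|<(1+2^{-k})a_\xi\},\qquad\alpha_k=\|a\one_{E_k}\|_{\ell^2}.
\]
Apply Lemma \ref{lem-random} with $b=4a\one_{E_k}$ and $\eps=2^{-2k-4}$. Denote the signed series by $f_k$ and its approximation by $G_k$, and set $F_{k+1}=F_k+G_k$.

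Both on and off $E_k$ we have $|\widehat F_k(\xi)+\widehat f_k(\xi)|\ge(1+2^{-k})a_\xi$. So each $\xi\in E_{k+1}$ satisfies $|\widehat G_k(\xi)-\widehat f_k(\xi)|>2^{-k-1}a_\xi$. Consequently
\[
\alpha_{k+1}\le2^{k+1}\|G_k-f_k\|_2\le2^{-k-1}\alpha_k.
\]
Thus $\alpha_k\le2^{-k(k+1)/2}$, while $\|G_k\|_\infty\le C2^{6k}\alpha_k$. Hence $F_k$ converges uniformly to some $F\in A(\D^3)$ with $\|F\|_\infty\le C$.

If $a_\xi>0$, then $\xi\notin E_k$ as soon as $\alpha_k<a_\xi$. Letting $k\to\infty$ gives $|\widehat F(\xi)|\ge a_\xi$.
\end{proof}

\begin{rem}
It follows that for $1\le q<2$ a family $(c_\xi)$ satisfies $(c_\xi\widehat F(\xi))\in\ell^q$ for all $F\in A(\D^3)$ if and only if it multiplies $\ell^2$ into $\ell^q$, that is, if and only if $c\in\ell^{2q/(2-q)}$.
\end{rem}

\subsection{Interpolation of Taylor coefficients}

\begin{proof}[Proof of the second statement of Theorem \ref{thm-main}]
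The map $F\mapsto\widehat F|_\Lambda$ from $A(\D^3)$ to $\ell^2(\Lambda)$ is onto if and only if its adjoint is bounded below. This means that
\begin{equation}\label{eq-adj}
\|v\|_2\le C_\Lambda\|v\|_*\qquad\text{for all }v\in H^2(\T^3)\text{ with spectrum in }\Lambda.
\end{equation}
Since $\|v\|_*\le\|v\|_1$, condition \eqref{eq-adj} implies that $\Lambda$ is a $\Lambda(2)$ set.

Conversely, let $\Lambda$ be a $\Lambda(2)$ set. By density the defining inequality holds for all functions in $L^2$ with spectrum in $\Lambda$, and in particular for each $D_sv$. Theorem \ref{thm-ineq} now gives
\[
\|v\|_2\le C\|v\|_{B_2}\le C_\Lambda\|v\|_{B_1}\le C_\Lambda\|v\|_*^{1/2}\|v\|_2^{1/2},
\]
and \eqref{eq-adj} follows.
\end{proof}

\begin{rem}
A product of three lacunary sets is a $\Lambda(2)$ set, by Minkowski's inequality and the one-variable case. So for every $a\in\ell^2(\N^3)$ there exists $F\in A(\D^3)$ with $\widehat F(2^j,2^k,2^l)=a_{jkl}$ for all $j,k,l$ and $\|F\|_\infty\le C\|a\|_{\ell^2}$.
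\end{rem}

\end{document}
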